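\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{The Erd\H os Matching Conjecture holds\\ for all but finitely many matching numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $s_0$ such that the Erd\H os Matching Conjecture holds for every matching number $s\ge s_0$, every uniformity $k$ and every $n\ge k(s+1)$. We also determine the extremal families. Chi, Sun and Wang recently proved the conjecture when $s$ is large in terms of $k$. We give an independent argument that works whenever $k$ and $s$ both exceed an absolute constant, and use their theorem only for the finitely many remaining $k$. The proof combines the spectrum of the Kneser graph, a reflection coupling for random sets, and a sharp inequality for infinitely divisible distributions.
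\end{abstract}

\section{Introduction}

The matching number $\nu(\F)$ of a family $\F\subseteq\binom{[n]}k$ is the largest number of pairwise disjoint members (edges) of $\F$. A \emph{clique} consists of all $k$-subsets of a set of size $k(s+1)-1$. A \emph{cover} consists of all $k$-sets meeting a fixed $s$-set. In 1965 Erd\H os \cite{E} conjectured that one of these is the largest family with $\nu(\F)\le s$. That is, for $n\ge k(s+1)$,
\begin{equation}\label{emc}
\nu(\F)\le s\quad\Longrightarrow\quad
|\F|\le\max\left\{\binom{k(s+1)-1}{k},\ \binom nk-\binom{n-s}k\right\}.
\end{equation}

\paragraph{Previous results.}
The conjecture is known for $s=1$ \cite{EKR}, for $k\le 3$ \cite{EG,LM,F3}, and for $n=k(s+1)$ \cite{Kl}. For unrestricted $k$, Frankl \cite{F13} proved it for $n\ge(2s+1)k-s$, and Frankl and Kupavskii \cite{FK} proved it for $n\ge\frac53sk-\frac23s$ and large $s$. In the range where the clique is extremal, Kolupaev and Kupavskii \cite{KK}, improving on Frankl \cite{F17}, proved it for $n<(s+1)(k+\frac1{100k})$ and $s>101k^3$. Frankl \cite{F20} and Guo and Lu \cite{GL} proved stability theorems near the clique, for fixed $k$ and large $s$.

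In 2026, Cao, Liu and Zhang \cite{CLZ} reached $n\ge(k+0.6)s$ for fixed $k\ge5$ and large $s$. Chi, Sun and Wang then covered all $n$.

\begin{thmA}[Chi, Sun and Wang \cite{CSW}]
For every $k\ge3$ there is $s(k)$ such that \eqref{emc} holds for all $s\ge s(k)$ and $n\ge k(s+1)$, with equality only for cliques or covers.
\end{thmA}

These two results use hypergraph regularity with $k$ fixed. When $k$ is large compared with $s$, the conjecture was, to my knowledge, open throughout the range $k(s+1)<n<\frac53sk-\frac23s$.

\paragraph{New results.}
We remove the dependence of $s$ on $k$.

\begin{thm}\label{main}
There are absolute constants $k_0$ and $s_0$ such that \eqref{emc} holds for all $n\ge k(s+1)$, with equality only for cliques or covers,
\begin{enumerate}
\item[(i)] whenever $k\ge k_0$ and $s\ge k_0$;
\item[(ii)] whenever $k\ge3$ and $s\ge s_0$.
\end{enumerate}
\end{thm}

We prove (i) without using Theorem A. Part (ii) then follows from Theorem A, by taking $s_0$ to be the maximum of $k_0$ and the numbers $s(k)$ with $3\le k<k_0$. The proof uses compactness and gives no numerical value for the constants. It does not settle the conjecture for $2\le s<s_0$.

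Since $k$ may now tend to infinity with $s$ fixed, we also obtain the biased-measure form of the conjecture.

\begin{cor}\label{biased}
Let $s\ge k_0$ and $0<p\le\frac1{s+1}$. If a family $\mathcal G$ of nonempty subsets of $[m]$ has no $s+1$ pairwise disjoint members, then
$\sum_{G\in\mathcal G}p^{|G|}(1-p)^{m-|G|}\le1-(1-p)^s$.
\end{cor}

\begin{proof}
For $p<\frac1{s+1}$, apply Theorem \ref{main}(i) to $\{A\in\binom{[n]}{k}:A\cap[m]\in\mathcal G\}$ with $k=\lfloor pn\rfloor$, and let $n\to\infty$. The density of the clique tends to $0$ and that of the cover tends to $1-(1-p)^s$. The endpoint follows by continuity.
\end{proof}

The range of $p$ is best possible, as the sets of size greater than $m/(s+1)$ show.

Theorem \ref{main} comes from one inequality about perfect matchings. Throughout, put
\[
q=s+1,\qquad N=qk-1,\qquad \alpha=1-1/e,\qquad\beta=1/e,\qquad\kappa=e-1 .
\]
A family is \emph{shifted} if replacing an element of an edge by a smaller element outside that edge always gives an edge. Call $\F\subseteq\binom{[qk]}k$ \emph{$(q,k)$-admissible} if it is shifted and has no perfect matching. Split such a family at its last vertex:
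\[
\F_0=\F\cap\binom{[N]}k,\qquad
\F_1=\left\{B\in\binom{[N]}{k-1}:B\cup\{qk\}\in\F\right\}.
\]
The clique $\mathcal Q=\binom{[N]}k$ and the cover $\C=\{A\in\binom{[qk]}k:A\cap[s]\neq\emptyset\}$ are admissible. The papers \cite{F20,GL} ask how much of the clique must be lost if no vertex is isolated. For shifted families we show that the loss is at least proportional to the degree of the last vertex, with the best possible constant.

\begin{thm}\label{trade}
There is $k_0$ such that, for $q,k\ge k_0$, every $(q,k)$-admissible family satisfies
\[
\frac{\binom Nk-|\F_0|}{\binom{N-s}k}\ \ge\ \frac{|\F_1|}{\binom N{k-1}-\binom{N-s}{k-1}},
\]
with equality only for $\F=\mathcal Q$ and $\F=\C$.
\end{thm}

\paragraph{Method.}
We delete the vertices of one edge and track a weighted mean of the densities of $\F_0$ and $\F_1$. The change is a linear function of the deleted edge, up to an error of norm $O(q^{-2})$, \emph{uniformly in $k$}. If no edge gives a gain of order $1/q$, then $\F$ essentially lies in a half-space. When the linear function is not negligible, a probabilistic inequality (Section \ref{s:id}) forces $\F$ to be close to $\C$. When it is negligible, a reflection argument (Section \ref{s:flat}) forces $\F$ to be close to $\mathcal Q$. In both cases we then find a gain directly. Since $\sum1/q$ diverges, a counterexample leads to a density greater than $1$.

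This iteration is in the spirit of Simonovits's progressive induction \cite{Si}. Spectral bounds for degrees in induced subgraphs of Kneser graphs appear in \cite{CEFL}. The reduction to $n=qk$ was suggested by the decomposition of extremal distributions in \cite{CSW}. Wen and Lv \cite{WL} use related spectral and moment arguments for the Manickam--Mikl\'os--Singhi conjecture.

\paragraph{Notation.}
We write $\mu(\cH)$ for the density of a uniform family $\cH$ on its ground set, $A(x)=|A\cap[x]|$, and $y_\pm=\max(\pm y,0)$.

\section{Theorem \ref{trade} implies Theorem \ref{main}(i)}

The standard shifts $S_{ij}$ preserve size, do not increase $\nu$, and lead to a shifted family in finitely many steps \cite{F87}. So first let $\F\subseteq\binom{[n]}k$ be shifted with $\nu(\F)\le s$. Its restriction to $[qk]$ is admissible. Let $\F_0,\F_1$ be the two parts of this restriction, and let $\overline{\F_0},\overline{\F_1}$ be their complements in $\binom{[N]}k$ and $\binom{[N]}{k-1}$. Let $\tau$ be the right-hand side in Theorem \ref{trade}. Then
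\begin{equation}\label{r0}
|\overline{\F_0}|\ge\tau\binom{N-s}k .
\end{equation}

We use Lov\'asz's form of the Kruskal--Katona theorem \cite[Ex.~13.31]{LoB}: for real $x\ge r$ and $l\le r$, the members of a family of at least $\binom xr$ $r$-sets contain at least $\binom xl$ distinct $l$-sets.

By shiftedness, every $(k-1)$-subset of a member of $\overline{\F_0}$ lies in $\overline{\F_1}$. If $\tau>1$, then \eqref{r0} gives $|\overline{\F_1}|\ge\binom{N-s}{k-1}$, which says that $\tau\le1$. Hence $\tau\le1$, and for some real $x\in[N-s,N]$,
\[
|\overline{\F_1}|=(1-\tau)\binom N{k-1}+\tau\binom{N-s}{k-1}=\binom x{k-1}.
\]
For $1\le l<k-1$, the ratio of the derivatives of $\binom x{l+1}$ and $\binom xl$ is
\[
\frac1{l+1}\Big(x-l+\Big(\sum_{i=0}^{l-1}\frac1{x-i}\Big)^{-1}\Big),
\]
which is positive and increasing for $x\ge k$. Thus $\binom xl$ is a concave function of $\binom x{k-1}$ for every $0\le l\le k-1$, and so $\binom xl\ge(1-\tau)\binom Nl+\tau\binom{N-s}l$.

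Fix $T\subseteq[n]\setminus[N]$ with $1\le|T|\le k$, and put $l=k-|T|$. If $S\subseteq[N]$ and $S\cup T\in\F$, then by shiftedness $S$ is contained in no member of $\overline{\F_1}$. The number of such $S$ is therefore at most $\tau\big(\binom Nl-\binom{N-s}l\big)$. Summing over $T$ and using \eqref{r0}, we get
\[
|\F|\le(1-\tau)\binom Nk+\tau\left(\binom nk-\binom{n-s}k\right),
\]
which proves \eqref{emc}.

Equality in \eqref{emc} forces equality in \eqref{r0}, so the restriction of $\F$ to $[qk]$ is $\mathcal Q$ or $\C$. By shiftedness, $\F$ is then contained in a clique or a cover, and hence equals it.

It remains to undo the shifts, as in \cite{LM}. Suppose that $\nu(\F)\le s$ and that $\F'=S_{ij}(\F)$ is a clique on a set $Q$ or a cover with centre $S$. Let $\mathcal D$ consist of the $(k-1)$-sets $D$ avoiding $i,j$ for which exactly one of $D\cup\{i\}$ and $D\cup\{j\}$ is in $\F$. If the choice between $i$ and $j$ is the same for all $D\in\mathcal D$, then $\F\cong\F'$. Otherwise $\mathcal D$ is nonempty. It then consists of all $(k-1)$-subsets of $Q\setminus\{i\}$, where $i\in Q$ and $j\notin Q$, or of $[n]\setminus(S\cup\{j\})$, where $i\in S$ and $j\notin S$. The disjointness graph on $\mathcal D$ is connected, so $\F$ has disjoint edges $D\cup\{i\}$ and $D'\cup\{j\}$ with $D,D'\in\mathcal D$. In both cases $\F'$ has $s-1$ disjoint edges avoiding these two. They also belong to $\F$, a contradiction. \qed

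\section{An inequality for infinitely divisible laws}\label{s:id}

For a finite measure $\xi$ on $\mathbb R$ with compact support, let $Y_\xi$ be the centred infinitely divisible random variable with
\[
\E e^{itY_\xi}=\exp\int\frac{e^{itx}-1-itx}{x^2}\,d\xi(x).
\]
The integrand is $-t^2/2$ at $x=0$, so an atom of $\xi$ at $0$ gives a Gaussian component. If $\xi=\sum_i\lambda_ix_i^2\delta_{x_i}$ is a finite sum with all $x_i\neq0$, we call $\xi$ \emph{simple}. In that case $Y_\xi=\sum_ix_i(Z_i-\lambda_i)$, with independent Poisson variables $Z_i$ of mean $\lambda_i$.

\begin{thm}\label{id}
Let $b\ge0$, and let $\xi\neq0$ have compact support in $[-b,\infty)$. Then $Y=Y_\xi$ satisfies
\[
\PP(Y\ge b)\le(e-1)\,\PP(Y<0).
\]
Equality holds only if $b=0$ and $\xi=a^2\delta_a$ for some $a>0$.
\end{thm}

For $b=0$ the inequality is a limiting form of Feige's conjecture, proved in \cite{Fu}. We need the negative jumps and the equality case as well.

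Let $T$ be uniform on $[0,1]$ and independent of $Y$. In this section put
\[
p=\PP(Y<0),\qquad m=\E Y_+=\E Y_-,\qquad M=\E Y_-^2,\qquad\omega(x)=\PP(Y+Tx\ge0).
\]
Then $p,m>0$, and $m^2\le pM$ by Cauchy--Schwarz. Also $x\omega(x)=\E(Y+x)_+-m$, and
\begin{equation}\label{om}
x(1-\omega(x))=\E\min(Y_-,x)\le m\quad(x\ge0),\qquad
|x|\,\omega(x)=\E\min(Y_+,|x|)\le m\quad(x<0).
\end{equation}
Finally let $\chi(x)=1/\max(1,x)$ and $\Lambda_j=\int\chi^j\,d\xi$, so that $\Lambda_2\le\Lambda_1$.

\begin{lm}\label{four}
\begin{enumerate}
\item[(a)] If $\varphi$ is continuous and piecewise polynomial with finitely many pieces, then $\E[Y\varphi(Y)]=\int\E\varphi'(Y+Tx)\,d\xi(x)$. In particular $M=\int(1-\omega)\,d\xi$.
\item[(b)] $\displaystyle\int_{x<0}\frac{1-p-\omega(x)}{|x|}\,d\xi(x)\le m$.
\item[(c)] $\displaystyle\int\frac{\omega(x)^2}{2m+x\omega(x)}\,d\xi(x)\le m$.
\item[(d)] For $0\le\tau\le1$ we have $M\ge\tau^2\Lambda_1^2e^{-\tau^2\Lambda_2}+\big(m-\tau\Lambda_1e^{-\tau^2\Lambda_2}\big)^2$.
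\end{enumerate}
\end{lm}

\begin{proof}
It suffices to prove (a), (c) and (d) for simple $\xi$. Indeed, take simple measures $\xi_n\to\xi$ weakly, supported in a fixed compact interval. Then $Y_{\xi_n}\to Y$ in law, and the moments of each order are bounded. For $\xi$-almost every $x$ the variable $Y+Tx$ has no atoms. For such $x$, the integrands at $x_n$ converge to the integrand at $x$ whenever $x_n\to x$. They are uniformly bounded, since the denominator in (c) is at least $m$. So the three statements pass to the limit.

For simple $\xi$, let $\Delta_ig$ be the change in a function $g$ of the $Z_i$ when $Z_i$ is increased by one. We use the Stein--Chen identity $\E[(Z_i-\lambda_i)g]=\lambda_i\E\Delta_ig$.

(a) Apply the identity to $g=\varphi(Y)$. For the last assertion take $\varphi(y)=-y_-$.

(b) Apply (a) to the function that is $0$ on $(-\infty,-\eps]$, is $1$ on $[0,\infty)$, and is linear in between. The left side is at most $m$, and the integrand is nonnegative. For $x<0$, as $\eps\to0$, the integrand tends to $\PP(0\le Y<|x|)/|x|\ge(1-p-\omega(x))/|x|$. Now use Fatou's lemma.

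(c) Let $U=Y_+$, $\eta_i=\E\Delta_iU=x_i\omega(x_i)$ and $W=\sum_iw_i(Z_i-\lambda_i)$, with real $w_i$. The identity gives $\E[UW]=\sum_i\lambda_iw_i\eta_i$. Applied twice, it gives
\[
\E[UW^2]=\sum_i\lambda_iw_i^2(m+\eta_i)+\sum_{i,j}c_{ij}\frac{w_i}{x_i}\frac{w_j}{x_j},
\qquad c_{ij}=\lambda_i\lambda_jx_ix_j\,\E\Delta_i\Delta_jU .
\]
The $c_{ij}$ are symmetric, and they are nonnegative because $y_+$ is convex. Since $0\le\Delta_iU/x_i\le1$,
\[
\sum_jc_{ij}=\lambda_ix_i\,\E[Y\Delta_iU]\le\lambda_ix_i^2m .
\]
Hence the double sum is at most $m\sum_i\lambda_iw_i^2$. Take $w_i=\eta_i/(2m+\eta_i)$, and let $S$ be the integral in (c). Then $\E[UW]=S$ and $\E[UW^2]\le S$. Cauchy--Schwarz gives $S^2\le mS$.

(d) Let $\ell_i=\tau x_i\chi(x_i)\le1$ and $\Pi=\prod_i(1-\ell_i)^{Z_i}e^{\lambda_i\ell_i}\ge0$, where $0^0=1$. Direct computation gives $\E\Pi=1$, $\E\Pi^2=e^{\tau^2\Lambda_2}$ and $\E[Y_-\Pi]\ge\E[-Y\Pi]=\tau\Lambda_1$. With $c=\tau\Lambda_1e^{-\tau^2\Lambda_2}$ we obtain
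\[
(m-c)^2\le\E(Y_--c\Pi)^2\le M-\tau^2\Lambda_1^2e^{-\tau^2\Lambda_2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{id}]
Assume that $\PP(Y\ge b)\ge\kappa p$. We show that $b=0$ and $\xi=a^2\delta_a$, in which case equality holds. The assumption gives $p\le\beta$, and
\[
\kappa p\le\omega(x)\le1-p\quad(-b\le x<0),\qquad\omega(x)\ge1-p\quad(x\ge0).
\]
Rescale $Y$ and $b$ so that $m=p$. Then $M\ge p$. Let
\[
\rho=\frac1M\int_{x<0}(1-\omega)\,d\xi\in[0,1].
\]

\emph{Case 1: $\rho\le\beta$.}
Put $\delta=1-p/(1-\kappa p)\in[0,1)$ and $y=1-\beta\delta$. Then $p=\beta(1-\delta)/(1-\alpha\delta)$. For $x\ge0$ we have $1-\omega\le p\chi$, using \eqref{om}. For $-b\le x<0$ we have $1-\omega\le(1-\kappa p)\chi$. Therefore
\[
\Lambda_1\ge M\Big(\frac{1-\rho}p+\frac\rho{1-\kappa p}\Big)=\frac Mp(1-\rho\delta)\ge\frac Mp\,y\ge y .
\]
Lemma \ref{four}(d) with $\tau^2=y/\Lambda_1$ now gives
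\begin{equation}\label{chain}
M\ge y\Lambda_1e^{-y}\ge\frac Mp\,y^2e^{-y}.
\end{equation}
Thus $(1-\delta)/(1-\alpha\delta)\ge(1-\beta\delta)^2e^{\beta\delta}$. On taking logarithms, the terms linear in $\delta$ cancel and we get
\[
\sum_{j\ge2}(1-\alpha^j-2\beta^j)\frac{\delta^j}j\le0 .
\]
All coefficients are positive, so $\delta=0$, $y=1$ and $p=\beta$.

Every inequality used for \eqref{chain} is therefore an equality. So $\Lambda_2=\Lambda_1=M/p$, and the square in (d) vanishes, which means $m=\sqrt{\Lambda_1}/e$. As $m=1/e$, we get $\Lambda_1=\Lambda_2=1$ and $M=m=p$. Hence $\xi$ is a probability measure on $(-\infty,1]$, and $Y_-=\one_{Y<0}$ almost surely. Lemma \ref{four}(a) with $\varphi(y)=-y_-^2$ gives
\[
p=\E Y_-^3=\int2\,\E(Y+Tx)_-\,d\xi\ge p\int(2-x)\,d\xi .
\]
So $\xi=\delta_1$. Now $Y$ has an atom at $0$ and $\PP(Y\ge0)=\kappa p$, which forces $b=0$.

\emph{Case 2: $\rho>\beta$.}
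Put $u=\kappa p$ and $v=1-ep\ge0$, so that $u+v=1-p$. Add $um$ times (c) to $vm$ times (b), and use $m^2\le pM$. This gives
\[
\int\Psi\,d\xi\le p(1-p)M,\qquad\text{where}\quad
\Psi=\frac{u\,\omega^2}{2+x\omega/m}+\one_{x<0}\,\frac{vm(1-p-\omega)}{|x|}.
\]
We shall find $R_+,R_->0$ such that $\Psi\ge p(1-p)R_+(1-\omega)$ for $x\ge0$ and $\Psi\ge p(1-p)R_-(1-\omega)$ for $-b\le x<0$. Integration then gives
\begin{equation}\label{R}
(1-\rho)R_++\rho R_-\le1 .
\end{equation}

For $x\ge0$, \eqref{om} gives $\Psi\ge u(1-\omega)\omega^2/(2-\omega)$. Since $\omega\ge1-p$, we may take
\[
R_+=\frac{\kappa(1-p)}{1+p}.
\]
For $x<0$ put $z=|x|\omega/m\in(0,1]$. The inequality we need is
\[
\frac{u\,\omega}{2-z}+\frac{v(1-p-\omega)}z\ \ge\ p(1-p)R_-\Big(\frac1\omega-1\Big).
\]
For fixed $z$, the left side minus the right side is concave in $\omega$. So it suffices to check $\omega=u$ and $\omega=1-p$, and it is enough that
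\begin{equation}\label{Rm}
R_-\le\frac{\kappa\,G}{(1-p)(1-\kappa p)}\quad\text{and}\quad R_-\le\frac{\kappa(1-p)}{2p},
\qquad\text{where } G=\inf_{0<z\le1}\Big(\frac{u^2}{2-z}+\frac{v^2}z\Big).
\end{equation}

Suppose that $p\le1/5$. Then $R_+>1$. Also $v\ge u$, so $G=u^2+v^2$, and
\begin{align*}
\kappa G-(1-p)(1-\kappa p)&=(\kappa-1)-e(2\kappa-1)p+\kappa(\kappa^2+e^2-1)p^2\\
&\ge0.718-6.624p+16p^2>0,
\end{align*}
because the last quadratic has negative discriminant. Both bounds in \eqref{Rm} thus exceed $1$. We may take $R_->1$, contradicting \eqref{R}.

Suppose that $1/5<p\le\beta$. Cauchy--Schwarz gives $G\ge(1-p)^2/2$, and we have $p\le1-\kappa p$. So we may take
\[
R_-=\frac{\kappa(1-p)}{2(1-\kappa p)}.
\]
This exceeds $1$, because $\kappa p>2-\kappa$. Moreover
\begin{align*}
2(1+p)(1-\kappa p)(\alpha R_++\beta R_--1)
&=\kappa(1-p)\big(2\alpha(1-\kappa p)+\beta(1+p)\big)-2(1+p)(1-\kappa p)\\
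&\ge0.804-4.469p+6.5p^2>0,
\end{align*}
again by the discriminant. So the left side of \eqref{R} exceeds $1$ at $\rho=\beta$ and at $\rho=1$, and hence in between. This is a contradiction.
\end{proof}

\section{Linear parts of functions of $k$-sets}

From now on, unless stated otherwise, $o(1)$ refers to a sequence along which both $q$ and $k$ tend to infinity, at arbitrary relative rates.

Let $A$ be uniform in $\binom{[N]}k$. Inner products and norms refer to this probability measure. Put
\[
p=\frac kN,\qquad p'=\frac{k(N-k)}{N(N-1)},\qquad\theta=\frac k{N-k}.
\]
All three are $(1+o(1))/q$. For a uniform $l$-subset $B$ of an $n$-set and real numbers $c_j$ with mean $\bar c$,
\begin{equation}\label{var}
\operatorname{Var}\sum_{j\in B}c_j=\frac{l(n-l)}{n(n-1)}\sum_j(c_j-\bar c)^2\le\frac ln\sum_jc_j^2 .
\end{equation}
The orthogonal projection of a function $f$ onto the linear functions of mean zero is
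\[
f^{(1)}(A)=\sum_{j\in A}\hat f_j,\qquad\hat f_j=\frac{N-1}{N-k}\big(\E[f\mid j\in A]-\E f\big).
\]
We have $\sum_j\hat f_j=0$, $\operatorname{Cov}(f,\one_{j\in A})=p'\hat f_j$ and $\|f^{(1)}\|_2^2=p'\sum_j\hat f_j^2$.

Let $Kf(E)$ be the average of $f$ over the $k$-subsets of $[N]\setminus E$. This is the normalized adjacency operator of the Kneser graph. Its eigenvalues are $(-1)^d\prod_{i=0}^{d-1}\frac{k-i}{N-k-i}$ for $0\le d\le k$. The eigenspaces for $d=0$ and $d=1$ are the constants and the linear functions of mean zero \cite{Lo}. So all eigenvalues are at least $-\theta$, and
\begin{equation}\label{kn}
\big\|Kf-\E f+\theta f^{(1)}\big\|_2\le\theta^2\|f\|_2 .
\end{equation}

We also use Hoeffding's comparison theorem \cite[Theorem 4]{Ho}: the mean of a convex function of a sample sum is no larger without replacement than with replacement. In particular, Chernoff's bounds hold for hypergeometric variables.

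\begin{lm}\label{small}
Let $0\le h\le1$ with $\E h\to0$. Let $J\subseteq[N]$ be such that $|\hat h_j|\le\eta$ for all $j\in J$, where $\eta\to0$. Then $p'\sum_{j\in J}\hat h_j^2=o(\E h)$. In particular, this holds for $J=\{j:\hat h_j<0\}$.
\end{lm}

\begin{proof}
Let $S=p'\sum_{j\in J}\hat h_j^2\le\|h\|_2^2\le\E h$ and $Z=\sum_{j\in J}\hat h_j(\one_{j\in A}-p)$. Then $\E[hZ]=S$. Hoeffding's comparison and $p\le2p'$ give $\E Z^4\le12S^2+8\eta^2S$. By H\"older's inequality, $S^4\le(\E h)^3\,\E Z^4$. Hence $S^3\le(\E h)^3(12\E h+8\eta^2)$. For the last assertion, note that $\hat h_j\ge-2\E h$.
\end{proof}

\begin{lm}\label{limit}
Let $c_1,\dots,c_N\in[-2,2]$ have sum zero, and suppose that $p\sum_jc_j^2\delta_{c_j}$ converges weakly to a finite measure $\xi$. Then $\sum_{j\in A}c_j$ converges in law to $Y_\xi$. The same holds with a uniform $(k-1)$-set in place of $A$.
\end{lm}

\begin{proof}
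We use a version of H\'ajek's coupling \cite{Ha}. Let $Z_j$ be independent Poisson variables of mean $p$. By characteristic functions, $\sum_jc_jZ_j\to Y_\xi$ in law. Obtain $A$ from $S=\{j:Z_j>0\}$ by adding or deleting $\big||S|-k\big|$ random elements. The variables $D_j=Z_j-\one_{j\in A}$ are exchangeable. Since $\E\big||S|-k\big|=O(kp+\sqrt k)$, we have $\E D_1^2=O(p^2+p/\sqrt k)=o(p)$. Therefore
\[
\E\Big(\sum_jc_jD_j\Big)^2=(\E D_1^2-\E D_1D_2)\sum_jc_j^2=o(1).
\]
Deleting a random element of $A$ changes the sum by a variable with second moment $\frac1N\sum_jc_j^2=O(1/k)$.
\end{proof}

\section{Families with nearly equal degrees}\label{s:flat}

The next lemma says that the fluctuations of one random set can be cancelled by those of another, at all scales at once.

\begin{lm}\label{reflect}
For every $\eps>0$ there is a positive integer $L_0$ with the following property. If $n\ge2k$ and $\mathcal A,\mathcal B\subseteq\binom{[n]}k$ satisfy $\mu(\mathcal A)+\mu(\mathcal B)\ge1+\eps$, then there are $A\in\mathcal A$ and $B\in\mathcal B$ with
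\[
A(x)+B(x)\le\frac{2kx}n+L_0\qquad(0\le x\le n).
\]
\end{lm}

\begin{proof}
In this proof $p=k/n$, $m$ is a large integer, and $o(1)$ refers to $m\to\infty$, uniformly in $n$ and $k$. Let $T_h=2\sum_{i=1}^h(m+i)^4$. If $k<T_1$, then any $L_0\ge2T_1$ works. Otherwise take the largest $h$ with $T_h\le k$, so that $k\le3T_h$.

For $1\le i\le2h$ put $t_i=m+\min(i,2h+1-i)$. Split $[n]$ into consecutive intervals $I_i=(x_{i-1},x_i]$ whose lengths are within $1$ of $nt_i^4/T_h$. Then $\lambda_i:=p|I_i|=\Theta(t_i^4)$. Define integers $r_i$ by
\[
r_1+\dots+r_i=\lfloor2px_i-d_i\rfloor,\qquad d_i=\big(m+\min(i,2h-i)\big)^{9/4}-m^{9/4}.
\]
Then $\sum_ir_i=2k$, and $e_i:=r_i-2\lambda_i=O(t_i^{5/4})$. In particular $\sum_ie_i^2/\lambda_i=o(1)$.

Call a $k$-set $A$ \emph{regular} if
\[
|A(x)-A(x_{i-1})-p(x-x_{i-1})|\le t_i^{2.1}\qquad\text{for all $i$ and all }x\in I_i .
\]
Apply Chernoff's bound at $O(t_i^4)$ points of each $I_i$, spaced at most $\lceil1/p\rceil$ apart. This shows that a uniform $A$ fails to be regular with probability at most $\sum_iO(t_i^4)\exp(-\Omega(t_i^{0.2}))=o(1)$.

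Let $z_i=|A\cap I_i|$ and $u_i=z_i-\lambda_i$. The law of $z=(z_i)$ is $\pi(z)=\prod_i\binom{|I_i|}{z_i}/\binom nk$. For $|u_i|\le\lambda_i/2$, Stirling's formula gives, uniformly in $p\le1/2$,
\[
\log\binom{|I_i|}{z_i}=C_i-z_i\log\frac p{1-p}-\frac{u_i^2}{2(1-p)\lambda_i}
+O\Big(\frac{1+|u_i|}{\lambda_i}+\frac{|u_i|^3}{\lambda_i^2}\Big),
\]
where $C_i$ does not depend on $z_i$. If $A$ is regular, the error term is $O(t_i^{-1.7})$ both at $z_i$ and at $r_i-z_i=\lambda_i+e_i-u_i$. Both $z$ and $r-z$ have coordinate sum $k$. So for regular $A$,
\[
\log\frac{\pi(r-z)}{\pi(z)}=\sum_i\frac{2e_iu_i-e_i^2}{2(1-p)\lambda_i}+o(1).
\]
The variable $\sum_ie_iu_i/\lambda_i$ has mean zero, and by \eqref{var} its variance is at most $\sum_ie_i^2/\lambda_i=o(1)$. Thus $\pi(r-z)/\pi(z)\to1$ in probability, and the laws of $z$ and $r-z$ have total variation distance $o(1)$.

We can therefore couple two uniform $k$-sets $A,B$ so that, with probability $1-o(1)$, both are regular and $|A\cap I_i|+|B\cap I_i|=r_i$ for all $i$. For large $m$, some such outcome has $A\in\mathcal A$ and $B\in\mathcal B$. For $x\in I_i$ it satisfies
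\[
A(x)+B(x)\le2px-d_{i-1}+2t_i^{2.1}\le2px+m^{9/4},
\]
because $d_{i-1}\ge(t_i-1)^{9/4}-m^{9/4}$.
\end{proof}

Let $\cH\subseteq\binom{[N]}l$ with $l\in\{k-1,k\}$. Write $d_j(\cH)$ for the density of $\cH$ among the $l$-sets containing $j$, and put
\[
\sigma(\cH)^2=\frac1q\sum_{j=1}^N\big(d_j(\cH)-\mu(\cH)\big)^2 .
\]
Projecting $\one_\cH$ onto the linear functions shows that
\begin{equation}\label{bessel}
\sigma(\cH)^2\le(1+o(1))\,\mu(\cH)(1-\mu(\cH)).
\end{equation}

\begin{pro}\label{flat}
If $(q,k)$-admissible families $\F$ satisfy $\sigma(\F_0)\to0$ and $\sigma(\F_1)\to0$, then $\mu(\F_0)+\mu(\F_1)\le1+o(1)$.
\end{pro}

\begin{proof}
Suppose that $\mu(\F_0)+\mu(\F_1)\ge1+2\eps$ along a subsequence. Put $L=L_0(\eps)+1$. For $\cH\in\{\F_0,\F_1\}$, let $\cH^\circ$ be the family of $A\in\binom{[N]}k$ for which some $A^*\in\cH$ satisfies
\begin{equation}\label{star}
A^*(x)\le(A(x)-L)_+\qquad\text{for all }x\le qk-q/4 .
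\end{equation}

\emph{Step 1: $\mu(\cH^\circ)\ge\mu(\cH)-o(1)$.}
Let $l$ be the uniformity of $\cH$, and fix an integer $M\ge2L$. Put $I=[Mq]$ and $R=\{j\in[N]:j>qk-q/4\}$. These sets are disjoint for large $k$.

Let $i\in I$ and $j\in R$. By shiftedness, the number of $S\in\cH$ with $i\in S$, $j\notin S$ and $(S\setminus\{i\})\cup\{j\}\notin\cH$ equals the difference of the degrees of $i$ and $j$. This is $\frac lN(d_i(\cH)-d_j(\cH))\binom Nl$. Call such triples $(S,i,j)$ \emph{exits}. By Cauchy--Schwarz and $\sigma(\cH)\to0$, there are $o(q)\binom Nl$ exits in all.

Take a uniform $l$-set $A_0$ and independent uniform elements $j_1,\dots,j_L$ of $R$. Let $\mathcal E$ be the event that $|A_0\cap I|\ge L$, that $|A_0\cap R|\le M$, and that the $j_t$ are distinct and lie outside $A_0$. By Chebyshev's and Markov's inequalities, $\PP(\mathcal E)\ge1-O(1/M)-o(1)$. On $\mathcal E$, obtain $A_t$ from $A_{t-1}$ by replacing its least element by $j_t$.

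Fix $t$, $S$ and $j$. If $\mathcal E$ holds and $A_{t-1}=S$, then the deleted elements lie in $I$, and $j_1,\dots,j_{t-1}$ lie in $S\cap R$, a set of size at most $M+L$. Hence
\[
\PP(\mathcal E,\ A_{t-1}=S,\ j_t=j)\le\frac{\big(|I|(M+L)\big)^{t-1}}{|R|^t\binom Nl}=\frac{O_{M,L}(1)}{q\binom Nl}.
\]
So the probability that some step uses an exit is $o(1)$. It follows that, with probability at least $\mu(\cH)-O(1/M)-o(1)$, the event $\mathcal E$ holds and $A_L\in\cH$. In that case \eqref{star} holds with $A^*=A_L$ for every $k$-set $A\supseteq A_0$. A random such $A$ is uniformly distributed, and $M$ is arbitrary, so Step 1 follows.

\emph{Step 2: a perfect matching.}
If $q$ is even, put $q'=q$ and $E=\emptyset$. If $q$ is odd, put $q'=q-1$ and choose $E\in\F_0$ such that restricting $\F_0^\circ$ and $\F_1^\circ$ to $[N]\setminus E$ changes their densities by $o(1)$. This is possible by \eqref{kn}, since $\mu(\F_0)\ge2\eps$.

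Apply Lemma \ref{reflect} to $\F_0^\circ$ and $\F_1^\circ$ on the ordered set $[N]\setminus E$, which has size $q'k-1$. We get $A\in\F_0^\circ$ and $B\in\F_1^\circ$ with
\[
A(x)+B(x)\le\frac2{q'}\big(x-E(x)\big)+L\qquad(x\le N).
\]
Take $A^*\in\F_0$ and $B^*\in\F_1$ as in \eqref{star}. Form a list of $q$ edges of $\F$, consisting of $q'/2$ copies of $A^*$, $q'/2$ copies of $B^*\cup\{qk\}$, and $E$ if $q$ is odd.

For every $x\le qk$, these edges contain at most $x$ elements of $[x]$, counted with multiplicity. For $x\le qk-q/4$ this follows from $A^*(x)+B^*(x)\le(A(x)+B(x)-L)_+$. For $qk-q/4<x<qk$ the count is at most $qk-q'/2\le x$. For $x=qk$ it is $qk$.

Sort all $qk$ occurrences of elements in nondecreasing order. The $t$-th is at least $t$; replace it by $t$. This turns the list into a partition of $[qk]$ into $k$-sets. All of them lie in $\F$ by shiftedness, a contradiction.
\end{proof}

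\section{Proof of Theorem \ref{trade}}

For $w\in[0.3,0.4]$ and a $(q,k)$-admissible family $\F$, put
\[
\Phi_w(\F)=(1-w)\mu(\F_0)+w\mu(\F_1),\qquad
\Phi_w^*(q,k)=\max\{\Phi_w(\mathcal Q),\Phi_w(\C)\}.
\]
Note that $\Phi_w(\mathcal Q)=1-w$. For $j=0,1$,
\[
1-\mu(\C_j)=\prod_{i=1}^{k-j}\Big(1-\frac{1-1/q}{k-i/q}\Big).
\]
As a function of $1/q\in[0,1/2]$, each factor lies in $[0,1]$ and has derivative $O(1/k)$. Therefore
\begin{equation}\label{drift}
\mu(\C_0),\ \mu(\C_1)=\alpha+o(1),\qquad|\Phi^*_w(q,k)-\Phi^*_w(q-1,k)|=O(q^{-2}),
\end{equation}
with an absolute implied constant.

Call an admissible family $\F$ \emph{$w$-bad} if $\F\notin\{\mathcal Q,\C\}$ and $\Phi_w(\F)\ge\Phi_w^*(q,k)$.

\begin{pro}\label{gain}
There are $\delta>0$ and $k_1$ with the following property. If $q,k\ge k_1$, $w\in[0.3,0.4]$, and $\F$ is $(q,k)$-admissible and $w$-bad, then some $(q-1,k)$-admissible family $\F'$ satisfies $\Phi_w(\F')\ge\Phi_w(\F)+\delta/q$.
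\end{pro}

\begin{proof}[Proof of Theorem \ref{trade} from Proposition \ref{gain}]
Choose $w$ with $\Phi_w(\C)=\Phi_w(\mathcal Q)$. By \eqref{drift}, $w=\beta+o(1)$, so $w\in[0.3,0.4]$ if $k_0$ is large. For this $w$, Theorem \ref{trade} says exactly that no $(q,k)$-admissible family is $w$-bad.

Suppose that there is one, and keep $w$ and $k$ fixed. By \eqref{drift}, after increasing $k_1$, Proposition \ref{gain} raises the excess $\Phi_w-\Phi_w^*$ by at least $\delta/(2q)$. The new family has positive excess, so it is again $w$-bad. Iterating, we reach a family with excess at least $\frac\delta2\sum_{j=k_1}^q1/j$. For large $q$ this is greater than $1$, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gain}]
If the proposition fails, there is a sequence of $w$-bad families $\F$, with $q,k\to\infty$, such that
\begin{equation}\label{nogain}
\Phi_w(\F')\le\Phi_w(\F)+o(1/q)\qquad\text{uniformly over all $(q-1,k)$-admissible }\F'.
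\end{equation}
We pass to subsequences freely. In particular we assume that $w$ converges, that $\mu(\F_0)\to a_0$ and that $\mu(\F_1)\to a_1$.

\medskip\noindent\textbf{The linear function.}
On $\binom{[N]}k$ define
\[
f_0=\one_{\F_0},\qquad f_1(A)=\frac1k\big|\{j\in A:A\setminus\{j\}\in\F_1\}\big|,\qquad f=(1-w)f_0+wf_1 .
\]
Then $\E f_1=\mu(\F_1)$ and $\E f=\Phi_w(\F)$. Shiftedness gives $f_1\le f_0$, so $a_1\le a_0$ and $f$ is supported on $\F_0$. Conditioning on whether the deleted element is $j$ gives
\[
\E[f_1\mid j\in A]-\E f_1=\Big(1-\frac1k-\frac{k-1}{k(N-k+1)}\Big)\big(d_j(\F_1)-\mu(\F_1)\big).
\]
Hence
\begin{equation}\label{coef}
\hat f_j=c_0\big(d_j(\F_0)-\mu(\F_0)\big)+c_1\big(d_j(\F_1)-\mu(\F_1)\big),
\end{equation}
where $c_0=1-w+o(1)$ and $c_1=w+o(1)$ do not depend on $j$. Both summands are nonincreasing in $j$, by shiftedness.

Write $Y(S)=\sum_{j\in S}\hat f_j$ for $S\subseteq[N]$, so that $Y=f^{(1)}$ on $k$-sets. The measures $p\sum_j\hat f_j^2\delta_{\hat f_j}$ have bounded mass and are supported in $[-2,2]$. We may assume that they converge weakly to a measure $\xi$, and that $\hat f_N\to-b$. Then $b\ge0$, and $\xi$ is supported in $[-b,2]$.

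Let $E\in\F_0$. The restriction of $\F$ to $[qk]\setminus E$, relabelled in order, is $(q-1,k)$-admissible, and its value of $\Phi_w$ is $Kf(E)$. So \eqref{nogain} gives
\begin{equation}\label{top}
Kf(E)\le\E f+o(1/q)\qquad\text{for all }E\in\F_0 .
\end{equation}
By \eqref{kn} and Chebyshev's inequality, for each fixed $\eps>0$,
\begin{equation}\label{half}
\PP\big(A\in\F_0,\ Y(A)<-\eps\big)=O(q^{-2}).
\end{equation}
In particular, this event has probability $O(1/q)$ even after conditioning on $j\in A$, for any $j$.

\medskip\noindent\textbf{Case 1: $\xi=0$.}
The two summands in \eqref{coef} are nonincreasing sequences with sum zero, so their inner product is nonnegative. Hence $\sigma(\F_0),\sigma(\F_1)\to0$, and Proposition \ref{flat} gives $a_0+a_1\le1$.

Put $g=1-f_0$, $\gamma=\E g$ and $\zeta=\E f_1$. Since $\Phi_w(\F)\ge1-w$, we have
\[
\gamma\le\frac w{1-w}\,\zeta\le\frac23\,\zeta .
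\]
In the limit, $a_1\le1-a_0\le\frac23a_1$. So $\gamma,\zeta\to0$. Also $\zeta>0$, since $\F\neq\mathcal Q$.

In the expansion of $\langle f_1^{(1)},g^{(1)}\rangle$ as a sum over $j$, a term is negative only if one of its two coefficients is negative. Lemma \ref{small} and Cauchy--Schwarz therefore give $\langle f_1^{(1)},g^{(1)}\rangle\ge-o(\zeta)$. By \eqref{kn} and the bound on the least eigenvalue of $K$,
\begin{equation}\label{avg}
\frac{\langle f_1,Kg\rangle}\zeta\le\gamma+o(1/q),\qquad\frac{\langle f_1,Kf_1\rangle}\zeta\ge\zeta-\theta .
\end{equation}

Choose $B\in\F_1$ uniformly. Let $V=[N]\setminus B$, a set of size $sk$, and let $\F'$ be the restriction of $\F$ to $V$. It is $(q-1,k)$-admissible, because $B\cup\{qk\}\in\F$. Adding a uniform element of $V$ to $B$ gives a random $k$-set with density $f_1/\zeta$. So the two left sides in \eqref{avg} are the expectations of $1-\mu(\F')$ and of the density of $\F_1$ on $V$, respectively.

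Let $v=\max V$. By shiftedness, $\F'_1$ contains every member of $\F_1$ inside $V\setminus\{v\}$. Deleting the last vertex of a shifted family does not decrease its density. Hence
\[
\E\mu(\F')\ge1-\gamma-o(1/q),\qquad\E\mu(\F'_1)\ge\zeta-\theta .
\]
Finally, $\mu(\F')=(1-\frac1s)\mu(\F'_0)+\frac1s\mu(\F'_1)$. It follows that
\begin{align*}
\E\Phi_w(\F')&=\frac{(1-w)s}{s-1}\,\E\mu(\F')+\Big(w-\frac{1-w}{s-1}\Big)\E\mu(\F'_1)\\
&\ge\Phi_w(\F)+\frac{1-2w-o(1)}q .
\end{align*}
This contradicts \eqref{nogain}.

\medskip\noindent\textbf{Case 2: $\xi\neq0$.}
By \eqref{half}, Lemma \ref{limit} and the portmanteau theorem, $\PP(Y_\xi\ge0)\ge a_0$.

A uniform $(k-1)$-set $B$ avoids $N$ with probability $1-o(1)$. If $B\in\F_1$ avoids $N$, then $B\cup\{N\}\in\F_0$. So \eqref{half}, conditioned on $N\in A$, shows that $\PP(B\in\F_1,\ Y(B)<b-2\eps)\to0$. Hence $\PP(Y_\xi\ge b)\ge a_1$. By Theorem \ref{id},
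\begin{equation}\label{tri}
a_1\le\PP(Y_\xi\ge b)\le\kappa\,\PP(Y_\xi<0)\le\kappa(1-a_0).
\end{equation}
As $0\le a_1\le a_0$, the point $(a_0,a_1)$ lies in the triangle with vertices $(0,0)$, $(1,0)$ and $(\alpha,\alpha)$. Since $\F$ is $w$-bad, $(1-w)a_0+wa_1\ge\max(1-w,\alpha)$ in the limit. So the point lies on the side opposite $(0,0)$, and equality holds throughout \eqref{tri}. Theorem \ref{id} now gives $b=0$ and $\xi=a^2\delta_a$ for some $a>0$. Consequently $a_0=a_1=\alpha$.

The sequence $\hat f_j$ is nonincreasing and $ps\to1$. Convergence to $a^2\delta_a$ therefore implies $p\sum_j(\hat f_j-a\one_{j\le s})^2\to0$. By \eqref{var}, for a uniform set $S$ of size $k$ or $k-1$,
\begin{equation}\label{poisson}
Y(S)-a\big(|S\cap[s]|-1\big)\to0\quad\text{in }L^2 .
\end{equation}
Together with \eqref{half}, this gives $\mu(\F_0\setminus\C_0)\to0$. Since $f_1\le f_0$ and $a_0=a_1=\alpha$, we get $\|f-\one_{\C_0}\|_2\to0$. Using \eqref{poisson} again,
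\[
a^2=\lim\|Y\|_2^2=\lim\langle Y,f\rangle=a(1-\alpha),
\]
so $a=\beta$.

Let $h(A)=f(A)\one_{A\cap[s]=\emptyset}$. Then $\E h\to0$. There are two subcases.

\medskip\noindent\emph{Case 2a: $\max_j\E[h\mid j\in A]\to0$.}
Let $c$ be the function defined from $\C$ in the same way as $f$ is defined from $\F$. Put
\[
\Delta^+=(1-w)\mu(\F_0\setminus\C_0)+w\mu(\F_1\setminus\C_1),
\]
and define $\Delta^-$ by exchanging $\F$ and $\C$. Since $\F$ is $w$-bad, $\Delta^-\le\Delta^+$ and $\Delta^+>0$. If a $(k-1)$-set misses $[s]$, then a random element added to it misses $[s]$ with probability $1-1/k$. So $\E h\ge\Delta^+/2>0$, and
\[
\|f-c\|_2^2\le\|f-c\|_1\le\Delta^++\Delta^-\le4\E h .
\]
Lemma \ref{small} with $J=[N]$ gives $\|h^{(1)}\|_2^2=o(\E h)$. By \eqref{kn} and Cauchy--Schwarz,
\begin{equation}\label{err}
\frac{\langle h,K(f-c)\rangle}{\E h}=\E f-\E c+o(1/q).
\end{equation}

For $l\in\{k-1,k\}$, a uniform $l$-subset of $[N]$ misses $[s]$ with probability
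\[
\prod_{i=0}^{s-1}\Big(1-\frac l{N-i}\Big)=\beta+o(1).
\]
Replacing $N$ by $N-k$ multiplies each factor by $1-(1+o(1))q^{-2}$, and so multiplies the product by $1-(1+o(1))/q$. Hence $Kc(E)=\E c+(\beta+o(1))/q$ for every $k$-set $E$ missing $[s]$. Adding this to \eqref{err} gives
\[
\frac{\langle h,Kf\rangle}{\E h}=\E f+\frac{\beta+o(1)}q .
\]
Since $h$ is supported on $\F_0$, this contradicts \eqref{top}.

\medskip\noindent\emph{Case 2b: for some fixed $\eta>0$, each family in the sequence has a vertex $j$ with $\E[h\mid j\in A]\ge\eta$.}
Necessarily $j\ge q$. Condition on $j\in A$. With probability at least $\eta$, the set $A$ lies in $\F_0$ and misses $[s]$. The set $A\setminus\{j\}$ is a uniform $(k-1)$-set conditioned on an event of probability $1-o(1)$, so \eqref{poisson} applies to it. Together with \eqref{half}, this gives a set $A$ with
\[
-o(1)\le Y(A)=\hat f_j-\beta+o(1).
\]
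Thus $\hat f_q\ge\hat f_j\ge\beta-o(1)$. Since $a_0=a_1=1-\beta$, \eqref{coef} forces $d_q(\F_0)\to1$ and $d_q(\F_1)\to1$.

Consider the link
\[
\mathcal L=\big\{S\subseteq\{q+1,\dots,qk\}:S\cup\{q\}\in\F\big\}.
\]
It is shifted. A perfect matching $S_1,\dots,S_q$ of $\mathcal L$ would give the perfect matching $S_1\cup\{1\},\dots,S_q\cup\{q\}$ of $\F$. So $\mathcal L$, relabelled in order, is $(q,k-1)$-admissible.

A uniform $k$-set or $(k-1)$-set containing $q$ misses $[s]$ with probability $\beta+o(1)$. Hence $\mu(\mathcal L_0)\to1$ and $\mu(\mathcal L_1)\to1$. By \eqref{bessel}, $\sigma(\mathcal L_0)\to0$ and $\sigma(\mathcal L_1)\to0$. This contradicts Proposition \ref{flat}, and completes the proof.
\end{proof}

\end{document}
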